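\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathsf{CP}}
\newcommand{\Flt}{\mathrm{Flt}}
\newcommand{\dist}{\mathrm{dist}}

\title{On the Worst-Case Depth of Cutting Planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The depth of a Cutting Planes proof counts the rounds of Chv\'atal--Gomory cuts that it uses. A CNF formula on $n$ variables never needs more than $n$ rounds. For general integer programs, the known refutations come from translating a branching proof, and the translation makes the depth as large as the size. In this way Cook, Coullard and Tur\'an showed in 1987 that a polytope in $\R^n$ with no integer point has Chv\'atal rank $n^{O(n)}$. The known lower bounds are linear.

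In this paper we show that the answer is polynomial: \emph{every} rational polytope in $\R^n$ with no integer point has Chv\'atal rank $\tilde O(n^{5.5})$, whatever its coefficients and diameter. We deduce that a polytope whose constraint matrix has subdeterminants at most $\Delta$ has rank $n^{O(1)}\Delta\log(2\Delta)$. This improves the bound $n^{O(n)}\Delta^{n+1}$ that follows from the work of Cook, Gerards, Schrijver and Tardos, and the dependence on $\Delta$ is optimal up to the logarithm. Finally, we prove that every polytope in the unit cube has rank $O(n^2)$. This matches the lower bound of Rothvo\ss{} and Sanit\`a and closes the gap left by Eisenbrand and Schulz.
\end{abstract}

\section{Introduction}

Integer programming solvers tighten a linear relaxation by adding cuts in rounds, with each round built on the previous ones. Proof complexity lets us ask how many rounds are necessary without committing to a rule for selecting cuts. The relevant proof system is \emph{Cutting Planes} ($\CP$) \cite{Chv73,CCT87}. Starting from the inequalities that define a polytope $P\subseteq\R^n$, it may take non-negative linear combinations, and it may pass from $cx\le\beta$ to $cx\le\lfloor\beta\rfloor$ when $c$ is integral.

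Making all such deductions at once gives the \emph{closure} $P'$. The number of closures needed to reach the convex hull of the integer points of $P$ is the \emph{Chv\'atal rank} of $P$. If $P$ is \emph{integer-free}, meaning that $P\cap\Z^n=\emptyset$, then its rank is the least depth of a $\CP$ refutation of $P$, up to a factor $O(\log n)$.

How large can the rank be? To our knowledge, the state of the art is as follows.
\begin{itemize}
\item \emph{Integer-free polytopes in $[0,1]^n$}, which include CNF formulas. The worst-case rank is exactly $n$ \cite{CCH89,BEHS99}.
\item \emph{Arbitrary polytopes in $[0,1]^n$.} The worst-case rank is between $\Omega(n^2)$ \cite{RS13} and $O(n^2\log n)$ \cite{ES03}.
\item \emph{Integer-free polytopes in $\R^n$.} The worst-case rank is between $\Omega(n)$ and $n^{O(n)}$ \cite{CCT87}.
\item \emph{Arbitrary polytopes in $\R^n$.} The rank is at most $n^{O(n)}\Delta^{n+1}$, where $\Delta$ bounds the subdeterminants of the constraint matrix \cite{CGST86,Sch86}.
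\end{itemize}

The two exponential bounds have the same origin. Lenstra's algorithm \cite{Len83} finds a direction in which $P$ meets only polynomially many lattice hyperplanes, and recurses on each slice. Cook, Coullard and Tur\'an \cite{CCT87} turned this branching proof into a $\CP$ proof by sweeping through the slices in order. A refutation of a slice can be lifted to $P$ once the slice is a \emph{face}, and this happens only after the preceding slices are gone. Each level of the recursion therefore multiplies the depth by the number of slices.

The same sweep underlies two more recent results: the $\CP$ refutations of the Tseitin formulas by Dadush and Tiwari \cite{DT20}, and the simulation of bounded-coefficient Stabbing Planes \cite{BFI18} by Fleming et al.~\cite{FGI21}. In both cases a shallow branching proof becomes an extremely deep $\CP$ proof, and Fleming et al.\ asked how much of this depth is inherent. For CNF formulas the question arises only under a size restriction, since $n$ rounds always suffice. For general integer programs it arises even when size is free, because the sweep has been the only way to construct refutations.

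\subsection{Our Results}

\subsubsection*{Shallow Refutations of Integer Programs}

Our main result is that polynomial depth always suffices. Write $\Flt(n)$ for the flatness constant, which is $O(n\log^3(2n))$ (see Section~\ref{sec:prelim}).

\begin{thm}\label{thm:main}
Every integer-free rational polytope $P\subseteq\R^n$ has Chv\'atal rank
\[
O\big(n^{7/2}\,\Flt(n)^2\big)=O\big(n^{11/2}\log^6(2n)\big).
\]
\end{thm}

The bound does not depend on the coefficients of $P$, on its diameter, or on its number of facets. In the language of proofs it reads as follows.

\begin{cor}\label{cor:cp}
Every system of integer linear inequalities that defines an integer-free polytope in $\R^n$ has a tree-like $\CP$ refutation of depth $n^{O(1)}$ with $2^{n^{O(1)}}$ lines.
\end{cor}

The proof of Theorem~\ref{thm:main} works on all branches of Lenstra's recursion simultaneously. Linear programming duality converts each flat direction of each slice into an inequality that is valid on the whole of $P$. We combine the slacks of these inequalities into a concave potential with polynomial range, and we show that every $n+2$ rounds raise a lower bound on this potential by one.

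\subsubsection*{Polytopes with Integer Points}

When $P$ has integer points its rank cannot be bounded in terms of $n$ alone. The classical example is the triangle with vertices $(0,0)$, $(1,0)$ and $(1/2,M)$, which has rank at least $M$ and subdeterminants $O(M)$ \cite[Chapter 23]{Sch86}. We show that, up to a logarithm and a polynomial in $n$, no polytope is worse.

\begin{thm}\label{thm:delta}
Let $P=\{x\in\R^n: Ax\le b\}$ be a polytope, where $b$ is rational and $A$ is an integer matrix whose subdeterminants are at most $\Delta$ in absolute value. Then $P$ has Chv\'atal rank $O(n^9\,\Delta\log(2\Delta))$.
\end{thm}

In particular, integer programs with polynomially bounded subdeterminants have polynomial rank.

\subsubsection*{The Unit Cube}

Our last result uses a separate argument and gives a tight bound.

\begin{thm}\label{thm:cube}
Every rational polytope $P\subseteq[0,1]^n$ has Chv\'atal rank at most $41n^2$.
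\end{thm}

Together with \cite{RS13}, this shows that the worst-case rank in the cube is $\Theta(n^2)$. Eisenbrand and Schulz derive a facet one binary digit at a time, and they pay $O(n)$ rounds for each of $O(n\log n)$ digits. We replace the digits by Diophantine approximations. A packing argument shows that only $O(n)$ scales, in total weight, can be expensive.

All three theorems concern depth alone. Our refutations may be exponentially large, so they do not decide whether \emph{small} proofs of the Tseitin formulas must be deep. We also do not claim that the exponents in Theorems~\ref{thm:main} and~\ref{thm:delta} are optimal.

\subsection{Related Work}

\paragraph{Upper Bounds on Rank.}
Chv\'atal \cite{Chv73} and Schrijver \cite{Sch80} proved that the rank is finite. Schrijver's lemma on faces is the basic tool in every later upper bound, including ours. The idea of scaling an objective one bit at a time is due to Bockmayr et al.~\cite{BEHS99} and Eisenbrand and Schulz \cite{ES03}. The schedule in Lemma~\ref{lem:schedule}, which treats all faces of the cube in parallel, is an adaptation of the argument in \cite{ES03}. Bhardwaj and Narayanan \cite{BN26} recently gave a polynomial bound on \emph{split} rank. Split cuts are stronger than Chv\'atal--Gomory cuts, so such bounds do not transfer to our setting.

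\paragraph{Lower Bounds and Tradeoffs.}
Rothvo\ss{} and Sanit\`a \cite{RS13} obtain their quadratic lower bound from a facet normal that is badly approximable over $\Omega(n)$ scales. Lemma~\ref{lem:approx} can be read as saying that no normal does better. Linear depth lower bounds for the Tseitin formulas appear in \cite{BGH06,FGI21}. Supercritical tradeoffs, in which small proofs must exceed the worst-case depth, were established for $\CP$ in \cite{FPR22,dRF25}. Theorem~\ref{thm:main} shows that the worst-case depth is polynomial for general integer programs as well.

\paragraph{Geometric Ingredients.}
Our quadratic potential was suggested by the argument of Dillon and Varadarajan \cite{DV23}, who bound the number of convex layers of a grid by peeling it with concentric spheres. The rounding in Lemma~\ref{lem:round} is Babai's nearest plane procedure \cite{Bab86}.

\section{Preliminaries}\label{sec:prelim}

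All polytopes are rational and may be empty. We count $Q$ and $\emptyset$ among the faces of a polytope $Q$.

\paragraph{Closure and Rank.}
The \emph{closure} of a non-empty polytope $Q\subseteq\R^n$ is
\[
Q'=\Big\{x\in Q:\ cx\ge\big\lceil\min_{y\in Q}cy\big\rceil\ \text{ for all } c\in\Z^n\Big\},
\]
and $\emptyset'=\emptyset$. Set $Q^{(0)}=Q$ and $Q^{(t+1)}=(Q^{(t)})'$. We call each application a \emph{round}. Rounds preserve integer points. The \emph{rank} of $Q$ is the least $t$ with $Q^{(t)}=Q_I$, where $Q_I$ is the convex hull of $Q\cap\Z^n$.

\begin{fact}[Schrijver \cite{Sch80}; see {\cite[Section 23.1]{Sch86}}]\label{fact:face}
The closure $Q'$ is a rational polytope, defined by finitely many of the inequalities above. If $F$ is a face of $Q$, then $F'=F\cap Q'$, and hence $F^{(t)}=F\cap Q^{(t)}$ for all $t$.
\end{fact}

We will use two simple consequences of the definition and of this fact. The first also holds with the inequalities reversed, by negating $c$.

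\begin{lem}\label{lem:advance}
Let $c\in\Z^n$ and $\beta\in\Z$, and suppose that $cx\ge\beta$ holds on $Q$. If the face $F=Q\cap\{cx=\beta\}$ satisfies $F^{(t)}=\emptyset$, then $cx\ge\beta+1$ holds on $Q^{(t+1)}$.
\end{lem}
\begin{proof}
By Fact~\ref{fact:face}, the compact set $Q^{(t)}$ misses $F$. So either it is empty or the minimum of $cx$ on it exceeds $\beta$. The next round rounds this minimum up.
\end{proof}

\begin{lem}\label{lem:thin}
Let $d\in\Z^n$, and suppose that $dx$ varies by less than $1$ on $Q$. Then either $Q'=\emptyset$, or $dx$ is constant and integral on $Q'$.
\end{lem}
\begin{proof}
On $Q'$ we have $\lceil\min_Q dx\rceil\le dx\le\lfloor\max_Q dx\rfloor$, and the upper bound is at most the lower bound.
\end{proof}

\paragraph{From Rank to Proofs.}
The following conversion is standard \cite{CCH89}. By linear programming duality, each inequality defining $Q^{(j+1)}$ is obtained from at most $n$ inequalities defining $Q^{(j)}$ by a non-negative combination and one rounding. If $Q^{(t)}=\emptyset$, then at most $n+1$ of its defining inequalities combine to a contradiction. Hence an integer-free polytope of rank $t\geq 1$ has a tree-like $\CP$ refutation of depth $O(t\log(2n))$ with $(n+1)^{O(t)}$ lines. Corollary~\ref{cor:cp} therefore follows from Theorem~\ref{thm:main}.

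\paragraph{Flatness.}
The \emph{width} of a non-empty polytope $Q$ in direction $d$ is $\max_Q dx-\min_Q dx$. Let $\Flt(n)$ be the least integer $f\ge1$ with the following property: for every $1\le m\le n$, every non-empty integer-free polytope in $\R^m$ has width at most $f$ in some direction $d\in\Z^m\setminus\{0\}$. A polytope that is not full-dimensional has width $0$ in some such direction. For the rest we use the flatness theorem.

\begin{fact}[Reis and Rothvoss \cite{RR23}]\label{fact:flat}
$\Flt(n)=O(n\log^3(2n))$.
\end{fact}

The older bound $\Flt(n)=O(n^2)$ of Kannan and Lov\'asz \cite{KL88} would also give a polynomial in Theorem~\ref{thm:main}.

\section{Shallow Refutations of Integer-Free Polytopes}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. Fix an integer-free polytope $P\subseteq\R^n$.

We first describe the idea when $P$ lies in a small box. Take a strictly concave quadratic function, together with all of its tangent planes that have integral normals. Suppose we have derived a common lower bound on all these tangents. A point at which one tangent is nearly tight must be close to the point of tangency, since otherwise a different tangent would violate the bound. Thus each tangent touches the current polytope in a face that is thin in every coordinate. By Lemma~\ref{lem:thin}, such a face disappears within $n$ rounds. All of the tangents then advance together, so the depth is governed by the range of the quadratic.

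In general there is no such box. There is one flat direction; within each lattice slice there is another, which depends on the slice; and so on. We will attach a quadratic to every partial sequence of directions, and we will reward longer sequences. On a thin face, the directions of the current sequence become integral. At that moment the flatness theorem offers a longer sequence, whose tangent violates the common bound.

\subsection{Chains and Tangents}

\begin{defn}
A \emph{chain} of length $k$, where $0\le k\le n$, is a sequence $\sigma=(d_1,u_1),\dots,(d_k,u_k)$ with the following properties.
\begin{itemize}
\item The vectors $d_1,\dots,d_k\in\Z^n$ can be completed to a basis of $\Z^n$.
\item Each $u_i$ is an affine function that is non-negative on $P$ and has the form
\begin{equation}\label{eq:triangular}
u_i(x)=d_ix+\sum_{j<i}\lambda_{ij}\,d_jx+\mu_i,\qquad \lambda_{ij},\mu_i\in\R .
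\end{equation}
\end{itemize}
\end{defn}

We place no bound on the numbers $\lambda_{ij}$ and $\mu_i$. Fix the integers
\[
f=\Flt(n),\qquad \kappa=\lceil\sqrt n\,\rceil+4,\qquad R=2nf+2,\qquad \alpha=4\kappa R,\qquad C=\alpha f+\kappa .
\]

\begin{defn}
The \emph{score} of a chain $\sigma$ of length $k$ is the function
\[
G_\sigma(x)=\sum_{i=1}^k\big(\alpha\,u_i(x)-\kappa\,u_i(x)^2\big)-kC .
\]
For $a\in[0,R]^k$, define the affine function
\[
L_{\sigma,a}(x)=\sum_{i=1}^k\big((\alpha-2\kappa a_i)\,u_i(x)+\kappa a_i^2\big)-kC .
\]
We call $L_{\sigma,a}$ a \emph{tangent} of $\sigma$ if its linear part lies in $\Z^n$. Its constant term may be any real number.
\end{defn}

The empty chain has exactly one tangent, namely the zero function. Expanding the square gives
\begin{equation}\label{eq:square}
L_{\sigma,a}(x)=G_\sigma(x)+\kappa\sum_{i=1}^k\big(u_i(x)-a_i\big)^2 .
\end{equation}
Moreover, $\alpha-2\kappa a_i\ge\alpha/2$, and so
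\begin{equation}\label{eq:lower}
L_{\sigma,a}(x)\ \ge\ \frac\alpha2\sum_{i=1}^k u_i(x)-nC\ \ge\ -nC\qquad\text{for all }x\in P .
\end{equation}

We need two technical lemmas. The first says that requiring an integral linear part costs very little.

\begin{lem}[Rounding]\label{lem:round}
Let $\sigma$ be a chain, and let $x\in P$ satisfy $u_i(x)\le R-1$ for all $i$. Then $\sigma$ has a tangent $L$ with $L(x)\le G_\sigma(x)+\kappa/4-1$.
\end{lem}

The second is the only place where we use that $P$ is integer-free.

\begin{lem}[Extension]\label{lem:extend}
Let $\sigma$ be a chain of length $k$, and let $x\in P$ satisfy $d_ix\in\Z$ for all $i\le k$. Then $k<n$, and $\sigma$ can be extended to a chain of length $k+1$ by a pair $(d_{k+1},u_{k+1})$ with $u_{k+1}(x)\le f$.
\end{lem}

Their proofs are in Section~\ref{sec:lemmas}. We first show how they imply the theorem.

\subsection{Advancing All Tangents at Once}

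Say that a polytope $Q\subseteq P$ has \emph{level} $r$ if $L(x)\ge r$ for every $x\in Q$ and every tangent $L$ of every chain. Chains are always defined with respect to the original polytope $P$.

\begin{lem}\label{lem:phase}
If $Q\subseteq P$ has level $r\le0$, then $Q^{(n+2)}$ has level $r+1$.
\end{lem}

\begin{proof}
Fix a chain $\sigma$ of length $k$ and a tangent $L=L_{\sigma,a}$. Write $L(x)=cx+\gamma$ with $c\in\Z^n$, and put $\beta=\lceil r-\gamma\rceil$. Since $cx\ge r-\gamma$ on $Q$, we have $cx\ge\beta$ on $Q'$. Consider the face
\[
F=Q'\cap\{cx=\beta\}
\]
of $Q'$. We will show that $F^{(n)}=\emptyset$. Lemma~\ref{lem:advance} then gives $cx\ge\beta+1$ on $Q^{(n+2)}$, and therefore $L\ge\beta+1+\gamma\ge r+1$ there, as required.

By the choice of $\beta$,
\begin{equation}\label{eq:tight}
L(x)<r+1\qquad\text{for all }x\in F .
\end{equation}
The argument has four steps.

\medskip\noindent\emph{Step 1: the slacks are bounded on $F$.}
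Let $x\in F$. By \eqref{eq:lower}, \eqref{eq:tight} and $r\le0$,
\[
\sum_{i=1}^k u_i(x)<\frac{2(nC+1)}{\alpha}=2nf+\frac{2(n\kappa+1)}{\alpha}\le 2nf+1=R-1 ,
\]
where the last inequality uses $\alpha\ge8\kappa(n+1)$. The slacks are non-negative, so each of them is at most $R-1$.

\medskip\noindent\emph{Step 2: each slack varies by less than $1$ on $F$.}
Let $x\in F$. By Step 1 and Lemma~\ref{lem:round}, there is a tangent $L^*$ of $\sigma$ with $L^*(x)\le G_\sigma(x)+\kappa/4-1$. Since $x\in Q$, we also have $L^*(x)\ge r$. Hence $G_\sigma(x)\ge r+1-\kappa/4$. Combining this with \eqref{eq:square} and \eqref{eq:tight},
\[
\kappa\sum_{i=1}^k\big(u_i(x)-a_i\big)^2=L(x)-G_\sigma(x)<\frac\kappa4 .
\]
So $|u_i(x)-a_i|<1/2$ for every $i$. The numbers $a_i$ do not depend on $x$, and $F$ is compact, so each $u_i$ varies by less than $1$ on $F$.

\medskip\noindent\emph{Step 3: $k$ rounds make the directions integral.}
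We claim that for each $j\le k$, either $F^{(j)}$ is empty or each of $d_1x,\dots,d_jx$ is constant and integral on $F^{(j)}$. This is vacuous for $j=0$. Suppose it holds for some $j<k$, and that $F^{(j)}\neq\emptyset$. By \eqref{eq:triangular}, the functions $u_{j+1}(x)$ and $d_{j+1}x$ differ by a constant on $F^{(j)}$. By Step 2, $d_{j+1}x$ then varies by less than $1$ on $F^{(j)}$. Lemma~\ref{lem:thin} gives the claim for $j+1$.

\medskip\noindent\emph{Step 4: no point survives.}
Suppose that $x\in F^{(k)}$. By Step 3 and Lemma~\ref{lem:extend}, we can extend $\sigma$ to a chain $\sigma^+$ with $u_{k+1}(x)\le f$. Since $G_\sigma\le L$ by \eqref{eq:square},
\[
G_{\sigma^+}(x)\le G_\sigma(x)+\alpha f-C\le L(x)-\kappa<r+1-\kappa .
\]
All slacks of $\sigma^+$ at $x$ are at most $R-1$, by Step 1 and because $f\le R-1$. So Lemma~\ref{lem:round} gives a tangent $L^+$ of $\sigma^+$ with
\[
L^+(x)\le G_{\sigma^+}(x)+\frac\kappa4-1<r-\frac{3\kappa}4<r .
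\]
This is impossible, because $x\in Q$ and $Q$ has level $r$. Therefore $F^{(k)}=\emptyset$, and so $F^{(n)}=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:lower}, $P$ has level $-nC$. Apply Lemma~\ref{lem:phase} for $r=-nC,\dots,0$ in turn. After $(n+2)(nC+1)$ rounds we obtain a polytope of level $1$. The zero function is a tangent, so this polytope is empty. Finally, $C=4\kappa Rf+\kappa=O(n^{3/2}f^2)$, so the number of rounds is $O(n^{7/2}f^2)$. The second form of the bound follows from Fact~\ref{fact:flat}.
\end{proof}

\subsection{Proofs of Lemma~\ref{lem:round} and Lemma~\ref{lem:extend}}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Let $k$ be the length of $\sigma$. By \eqref{eq:triangular}, the linear part of $L_{\sigma,a}$ is $\sum_{j\le k}\theta_jd_j$, where
\[
\theta_j=(\alpha-2\kappa a_j)+\sum_{i>j}(\alpha-2\kappa a_i)\lambda_{ij}.
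\]
Choose $a_k,a_{k-1},\dots,a_1$ in this order. Once $a_{j+1},\dots,a_k$ are fixed, letting $a_j$ run over the interval $[u_j(x),\,u_j(x)+\frac1{2\kappa})$ makes $\theta_j$ run over a half-open interval of length $1$. We pick the value of $a_j$ for which $\theta_j$ is an integer.

The resulting linear part is an integer vector. Also $a\in[0,R]^k$, because $0\le u_j(x)\le R-1$. So $L=L_{\sigma,a}$ is a tangent, and by \eqref{eq:square},
\[
L(x)-G_\sigma(x)\le\kappa\cdot k\cdot\frac1{4\kappa^2}\le\frac n{4\kappa}\le\frac\kappa4-1 .
\]
The last inequality holds because $\kappa(\kappa-4)\ge n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
After a unimodular change of coordinates we may assume that $d_i$ is the $i$th unit vector for each $i\le k$. Let $z=(x_1,\dots,x_k)\in\Z^k$. If $k=n$, then $x$ is an integer point of $P$, which is impossible. So $k<n$.

The slice $S=\{w\in\R^{n-k}:(z,w)\in P\}$ is a non-empty rational polytope, and it is integer-free. It therefore has width at most $f$ in some direction $e\in\Z^{n-k}\setminus\{0\}$. Dividing $e$ by the greatest common divisor of its entries can only reduce the width, so we may take $e$ to be primitive. Set $d_{k+1}=(0,e)$. Then $d_1,\dots,d_{k+1}$ can be completed to a basis of $\Z^n$.

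Let $\mu=\min\{d_{k+1}y: y\in P,\ d_iy=z_i\text{ for all }i\le k\}$. This linear program is feasible and bounded. By duality, there are real multipliers $\lambda_1,\dots,\lambda_k$ for its equality constraints such that
\[
u_{k+1}(y):=d_{k+1}y+\sum_{i\le k}\lambda_i(d_iy-z_i)-\mu\ \ge\ 0\qquad\text{for all }y\in P .
\]
This function has the form \eqref{eq:triangular}. Its value at $x$ is $d_{k+1}x-\mu$, which is at most the width of $S$ in direction $e$, and hence at most $f$.
\end{proof}

\section{Rank and Subdeterminants}

In this section we prove Theorem~\ref{thm:delta}. Let $t(n)$ denote the bound of Theorem~\ref{thm:main}. We begin by noting that the depth of an inequality is controlled by its additive integrality gap.

\begin{lem}\label{lem:gap}
Let $Q\subseteq\R^n$ be a polytope, let $c\in\Z^n$, and let $\delta$ and $g\ge0$ be integers. Suppose that $cx\le\delta$ holds on $Q\cap\Z^n$ and that $cx\le\delta+g$ holds on $Q$. Then $cx\le\delta$ holds after $g\,(t(n)+1)$ rounds.
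\end{lem}
\begin{proof}
Suppose that $cx\le\beta$ holds on the current polytope, for an integer $\beta>\delta$. The face on which $cx=\beta$ is integer-free. By Theorem~\ref{thm:main} and Lemma~\ref{lem:advance}, the inequality $cx\le\beta-1$ holds after $t(n)+1$ further rounds. Repeat this $g$ times.
\end{proof}

The gap of a facet of $P_I$ can be exponential in $n$, so we will approach each facet through a sequence of objectives with small gaps. We use two classical theorems.

\begin{fact}[\cite{CGST86}; see {\cite[Theorems 17.2 and 17.4]{Sch86}}]\label{fact:cgst}
Let $P=\{x\in\R^n:Ax\le b\}$ be a polytope with $P_I\ne\emptyset$, where $A$ is integral and has subdeterminants at most $\Delta$ in absolute value.
\begin{enumerate}
\item For every $c$ and every maximizer $v$ of $cx$ over $P$, there is a maximizer $z$ of $cx$ over $P\cap\Z^n$ with $\|v-z\|_\infty\le n\Delta$.
\item $P_I$ is defined by inequalities $cx\le\delta$ with $c\in\Z^n$ and $\|c\|_\infty\le n^{2n}\Delta^n$.
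\end{enumerate}
\end{fact}

We need the first item in a slightly different form. If $B$ consists of $n$ rows of $A$, then $z$ can be chosen so that
\begin{equation}\label{eq:prox}
\|B(v-z)\|_\infty\le2n\Delta .
\end{equation}
To see this, apply the first item to the system $Ax\le b$, $Bx-s\le0$, $s-Bx\le0$ in the $2n$ variables $(x,s)$. Its subdeterminants are still at most $\Delta$. Indeed, a non-singular square submatrix contains at most one row from each opposite pair. Expanding along its $s$-columns then leaves, up to sign, either $1$ or a subdeterminant of $A$.

\begin{proof}[Proof of Theorem~\ref{thm:delta}]
If $P_I=\emptyset$, apply Theorem~\ref{thm:main}. Otherwise, fix an inequality $cx\le\delta$ from the second item of Fact~\ref{fact:cgst}. It suffices to show that it holds after the stated number of rounds.

Choose an optimal basis for the linear program $\max_P cx$. This gives a vertex $v$ and a non-singular matrix $B$, formed by $n$ rows of $A$ that are tight at $v$, such that $c=yB$ with $y\ge0$. In particular $Bx\le Bv$ on $P$. By Cramer's rule, $w=|\det B|\,y$ is a non-negative integer vector with $\|w\|_\infty\le n\Delta\|c\|_\infty$. So $\|w\|_\infty<2^m$ for some $m=O(n\log(2n\Delta))$. For $0\le j\le m$ put
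\[
c_j=\lfloor w/2^{m-j}\rfloor\,B,\qquad \delta_j=\max\{c_jx:x\in P\cap\Z^n\},
\]
where the floor is taken entrywise. Then $c_0=0$ and $c_m=|\det B|\,c$. Each $c_j$ is a non-negative combination of the rows of $B$, and so it is maximized over $P$ at $v$.

The inequality $c_0x\le\delta_0$ holds on $P$. Suppose that $c_jx\le\delta_j$ holds on the current polytope $Q$. We have $c_{j+1}=2c_j+eB$ for some $e\in\{0,1\}^n$, and therefore
\[
c_{j+1}x\le2\delta_j+eBv\qquad\text{for all }x\in Q .
\]
On the other hand, let $z$ be an integer maximizer of $c_j$ that satisfies \eqref{eq:prox}. Then
\[
\delta_{j+1}\ge c_{j+1}z=2\delta_j+eBz\ge2\delta_j+eBv-2n^2\Delta .
\]
Thus $c_{j+1}x\le\delta_{j+1}+2n^2\Delta$ holds on $Q$. We may take $\Delta$ to be an integer, so by Lemma~\ref{lem:gap} the inequality $c_{j+1}x\le\delta_{j+1}$ holds after $2n^2\Delta\,(t(n)+1)$ more rounds.

After $m$ such steps we have $c_mx\le\delta_m$, which implies $cx\le\delta$. The total number of rounds is
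\[
O\big(n^3\Delta\log(2n\Delta)\,t(n)\big)=O\big(n^9\Delta\log(2\Delta)\big).\qedhere
\]
\end{proof}

\section{The Rank of Polytopes in the Unit Cube}

We now prove Theorem~\ref{thm:cube}. As in the previous section, we reach a facet normal $c$ through a sequence of integer vectors, each close to a multiple of its predecessor. The cost of a step is proportional to its error. Binary expansion can incur constant error in each of $\Theta(n\log n)$ steps. The next lemma shows that a better choice has total error $O(n)$, however large $c$ is.

\begin{lem}\label{lem:approx}
For every $c\in\Z^n\setminus\{0\}$ there are integer vectors $0=c_0,c_1,\dots,c_m=c$, with $m\le\log_2\|c\|_\infty+2$, and reals $\lambda_j\ge0$, such that the errors $r_j=c_j-\lambda_jc_{j-1}$ satisfy
\[
\max_j\|r_j\|_\infty\le\frac52\qquad\text{and}\qquad\sum_{j=1}^m\|r_j\|_\infty\le14n .
\]
\end{lem}

We first use the lemma to prove the theorem, and we prove the lemma in Section~\ref{sec:approx}.

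\subsection{Settling All Faces in Parallel}

Fix a polytope $P\subseteq[0,1]^n$. For a face $\Phi$ of the cube, say that $c\in\Z^n$ is \emph{settled} on $\Phi$ at time $t$ if
\[
\max\{cx:x\in P^{(t)}\cap\Phi\}\le\max\{cx:x\in P\cap\Phi\cap\Z^n\},
\]
where $\max\emptyset=-\infty$. A settled vector remains settled at all later times.

The set $P^{(t)}\cap\Phi$ is a face of $P^{(t)}$. By Fact~\ref{fact:face}, we may therefore compute its later closures on their own. We will also use the following observation.
\begin{itemize}
\item[$(*)$] If $\dim\Phi\ge1$ and a polytope $Q\subseteq\Phi$ misses every facet of $\Phi$, then $Q'=\emptyset$.
\end{itemize}
This holds because any coordinate that is free on $\Phi$ lies strictly between $0$ and $1$ on $Q$.

\begin{lem}\label{lem:schedule}
Let $0=c_0,\dots,c_m$ be integer vectors with $c_j=\lambda_jc_{j-1}+r_j$ and $\lambda_j\ge0$. Put $g_j=\lceil\|r_j\|_1\rceil$ and $h=\max\{1,2g_1,\dots,2g_m\}$. Then $c_j$ is settled on every $d$-dimensional face of the cube at time
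\[
T(d,j)=dh+2\sum_{i\le j}g_i .
\]
\end{lem}

\begin{proof}
We use induction on $d+j$. On a vertex of the cube, every vector is settled at time $0$. So let $\Phi$ have dimension $d\ge1$.

Suppose first that $P\cap\Phi$ is integer-free. By induction, $P^{(T(d-1,0))}$ misses every facet of $\Phi$. By $(*)$, one more round removes all of $\Phi$. Since $T(d-1,0)+1\le T(d,0)$, every $c_j$ is settled on $\Phi$ in time.

Now suppose that $P\cap\Phi$ has an integer point. The case $j=0$ is trivial, so let $j\ge1$. Set
\[
t_0=\max\{T(d-1,j),\,T(d,j-1)\},\qquad Q=P^{(t_0)}\cap\Phi .
\]
Let $\delta$ be the maximum of $c_jx$ over the integer points of $P\cap\Phi$, and let $z$ maximize $c_{j-1}x$ over the same set. The vector $c_{j-1}$ is settled on $\Phi$ at time $t_0$. So for all $x\in Q$,
\[
c_jx=\lambda_jc_{j-1}x+r_jx\le\lambda_jc_{j-1}z+r_jz+\|r_j\|_1\le\delta+g_j .
\]
Moreover, $c_j$ is settled on the facets of $\Phi$ at time $t_0$, so $c_jx\le\delta$ wherever $Q$ meets one of them.

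Suppose that $c_jx\le\beta$ holds on some closure of $Q$, for an integer $\beta>\delta$. The face on which $c_jx=\beta$ misses every facet of $\Phi$. By $(*)$ and Lemma~\ref{lem:advance}, the inequality $c_jx\le\beta-1$ holds two rounds later. Hence $c_j$ is settled on $\Phi$ at time $t_0+2g_j$, and this is at most $T(d,j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
If $P_I=\emptyset$, then Lemma~\ref{lem:schedule} with $m=0$ gives rank at most $n$. Otherwise $P_I$ is a $0/1$ polytope. By Cramer's rule it is defined by inequalities $cx\le\delta$ with $c\in\Z^n\setminus\{0\}$ and $\|c\|_\infty\le n^n$ (see \cite{ES03}).

For each such $c$, take the sequence from Lemma~\ref{lem:approx}. It has $m\le n\log_2n+2$ and $g_j\le n\|r_j\|_\infty+1$. Therefore $h\le5n+2$ and $\sum_jg_j\le14n^2+m$. By Lemma~\ref{lem:schedule}, $c$ is settled on the whole cube by time
\[
n(5n+2)+28n^2+2n\log_2n+4\le41n^2 .\qedhere
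\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:approx}}\label{sec:approx}

\begin{proof}
Let $m=\lceil\log_2\|c\|_\infty\rceil+1$. For $1\le j\le m$ define
\[
I_j=[2^{j-m-1},\,2^{j-m}],\qquad \varepsilon_j=\min_{t\in I_j}\dist_\infty(tc,\Z^n)\le\frac12 .
\]
Choose $t_j\in I_j$ and $c_j\in\Z^n$ with $\|c_j-t_jc\|_\infty=\varepsilon_j$. For $j=m$ we choose $t_m=1$ and $c_m=c$.

Put $\lambda_1=0$. Since $\|t_1c\|_\infty\le1$ and $c_1$ is an integer vector within $1/2$ of $t_1c$, we have $\|r_1\|_\infty\le1$. For $j\ge2$ put $\lambda_j=t_j/t_{j-1}\le4$. Then
\[
r_j=(c_j-t_jc)-\lambda_j(c_{j-1}-t_{j-1}c),\qquad\text{so}\qquad\|r_j\|_\infty\le\varepsilon_j+4\varepsilon_{j-1}\le\frac52 .
\]
It remains to bound $\sum_j\varepsilon_j$.

\medskip\noindent\textbf{Claim.} For $0<\eta<1/2$, at most $2n\log_2(1/\eta)$ indices $j$ have $\varepsilon_j>\eta$.

\medskip\noindent\emph{Proof of Claim.}
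Let $J$ be the set of such indices of one fixed parity. Let $\theta_j=\frac34\cdot2^{j-m}$ be the midpoint of $I_j$, and for $S\subseteq J$ let $\tau_S=\sum_{j\in S}\theta_j$.

Take distinct $S,S'\subseteq J$, and let $j$ be the largest index on which they differ. The smaller indices contribute at most $\theta_j(\frac14+\frac1{16}+\cdots)=\theta_j/3$ to $\tau_S-\tau_{S'}$ in absolute value. Hence
\[
|\tau_S-\tau_{S'}|\in\big[\tfrac23\theta_j,\ \tfrac43\theta_j\big]=I_j .
\]
Since $\varepsilon_j>\eta$, the points $\tau_Sc$ and $\tau_{S'}c$ are at $\ell_\infty$-distance greater than $\eta$ in the torus $\R^n/\Z^n$. So the $2^{|J|}$ cubes of side $\eta$ centred at the points $\tau_Sc$ are pairwise disjoint in the torus. Comparing volumes gives $2^{|J|}\eta^n\le1$, that is, $|J|\le n\log_2(1/\eta)$. Summing over the two parities proves the claim.

\medskip
By the claim,
\[
\sum_{j=1}^m\varepsilon_j=\int_0^{1/2}\big|\{j:\varepsilon_j>\eta\}\big|\,d\eta\le2n\int_0^{1/2}\log_2\frac1\eta\,d\eta=n\Big(1+\frac1{\ln2}\Big)\le\frac52\,n .
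\]
Therefore $\sum_j\|r_j\|_\infty\le1+5\sum_j\varepsilon_j\le14n$.
\end{proof}

\section{Conclusion}

Several questions remain. The first is the correct exponent in Theorem~\ref{thm:main}. We know of no integer-free polytope with superlinear rank, so it is still possible that general integer programs are no deeper than CNF formulas.

The second concerns size. The sweep of \cite{CCT87} has size and depth $n^{O(n)}$, whereas Corollary~\ref{cor:cp} achieves polynomial depth with a larger exponent in the size. Can size $n^{O(n)}$ and polynomial depth be achieved together? Our argument does not flatten an arbitrary Stabbing Planes proof while keeping it small. In Step 4 of Lemma~\ref{lem:phase} we must be able to extend a chain on \emph{whichever} lattice slice the face lands in, and a given branching tree supplies directions only for its own slices.

Finally, small rank should not be expected to yield fast algorithms: Del Pia \cite{DP26} has shown that integer programming over polytopes of rank one is already as hard as lattice problems. Still, it would be interesting to know whether advancing many tangents together, instead of sweeping one direction at a time, is a useful way to select cuts in branch-and-cut solvers.

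\end{document}
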